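\documentclass[11pt]{amsart}
\usepackage[UKenglish]{babel}
\usepackage{amssymb,mathrsfs,mathtools,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title[The Heisenberg relation in Murray--von Neumann algebras]{The Heisenberg relation and commutators in Murray--von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study commutator maps on the algebra of operators affiliated with a von Neumann algebra of type $\mathrm{II}_1$.
Our main result is that the Heisenberg relation $PQ-QP=I$ has a solution in this algebra, which answers a question of Kadison and Liu.
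The operator $P$ can be chosen bounded, and in that case we find the least possible growth of the singular values of $Q$, including the constant in the exponent.
We also prove that every affiliated operator is a single commutator.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ be a finite von Neumann algebra and $\U(\M)$ the set of closed, densely defined operators affiliated with $\M$. Murray and von Neumann~\cite{MvN36} discovered that $\U(\M)$ becomes an algebra when sums and products are replaced by their closures. Each $P\in\U(\M)$ therefore induces a \emph{commutator map}
\[
Q\mapsto \Delta_P(Q)=[P,Q]=PQ-QP
\]
on $\U(\M)$. This paper decides whether the \emph{Heisenberg relation}
\begin{equation}\label{heis}
PQ-QP=I
\end{equation}
can hold in $\U(\M)$. A trace argument excludes summands of type $\mathrm{I}$, so the question concerns algebras of type $\mathrm{II}_1$.

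By the theorem of Wintner~\cite{Win47} and Wielandt~\cite{Wie49}, \eqref{heis} has no bounded solution. Kadison and Liu~\cite{KL14} proved that the commutator of two self-adjoint elements of $\U(\M)$ is never a non-zero scalar, and they asked what happens without self-adjointness. Their question is also known as the Heisenberg--von Neumann puzzle. Ber, Sukochev and Zanin~\cite{BSZ18} ruled out the case where one of the operators is normal, and Nayak~\cite{Nay20} showed that at least one of them must lie outside every $L^p(\M)$, $p>0$. The strongest earlier positive result known to us is due to Kadison, Liu and Thom~\cite{KLT20}, who wrote $I$ as a sum of two commutators.

The question is also part of the wider problem of describing the commutators in a given algebra. This was done by Shoda~\cite{Sho36} for matrices, by Brown and Pearcy~\cite{BP65} for the bounded operators on a Hilbert space, and recently by Zhichao Liu~\cite{Liu26} for the compact operators. For bounded commutators in finite von Neumann algebras we refer to Wang~\cite{Wan26}.

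One step of our construction resembles a computation of Gilmore, Saksman and Tylli~\cite{GST17}. They encode each subdiagonal of a matrix by its generating function, on which the commutator map $\Delta_B$ of the backward shift acts as multiplication by $1-z$. They then use the zero at $z=1$ to show that no multiple of $\Delta_B$ is hypercyclic on the compact operators. In these terms our approximate solutions correspond to division by $1-z$. For finite matrices the zero at $z=1$ then costs only an error of small rank. The division leaves a constant of integration free, and a suitable matrix-valued constant allows us to fit the approximate solutions together into a convergent sequence.

In Section~\ref{sec:growth} we show that if $P$ is bounded, then \eqref{heis} forces the generalised singular values of $Q$ to satisfy
\begin{equation}\label{intro}
\limsup_{t\to0}\, t\log\mu_t(Q)\ge1 .
\end{equation}
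In Section~\ref{sec:noncentral} we represent non-central operators as commutators. Section~\ref{sec:main} contains the main result, Theorem~\ref{thm:main}, which gives a solution of \eqref{heis} with $P$ bounded and with equality in \eqref{intro}. It follows that every element of $\U(\M)$ is a single commutator whenever $\M$ is of type $\mathrm{II}_1$.

\section{Background and Setting}\label{sec:background}

Unless stated otherwise, $\M$ is a von Neumann algebra of type $\mathrm{II}_1$ with a faithful normal tracial state $\tau$. It need not be a factor. The \emph{generalised singular values} of $T\in\U(\M)$ are
\[
\mu_t(T)=\inf\{\lVert Te\rVert : e\in\M \text{ a projection},\ \tau(I-e)\le t\},\qquad t>0 .
\]
The infimum is attained at the spectral projection of $|T|$ for $[0,\mu_t(T)]$. We measure the growth of $T$ by
\[
\gamma(T)=\limsup_{t\to0}\,t\log^+\mu_t(T).
\]
Recall that $T_k\to T$ \emph{in measure} if $\mu_t(T_k-T)\to0$ for every $t>0$. We use the following standard facts.

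\begin{enumerate}[(i)]
\item In the measure topology $\U(\M)$ is a complete Hausdorff topological algebra, and $\M$ is dense in it~\cite{Nel74}.

\item For $T,T'\in\U(\M)$ and $A,A'\in\M$ one has
\begin{gather*}
\mu_{s+t}(T+T')\le\mu_s(T)+\mu_t(T'),\qquad \mu_{s+t}(TT')\le\mu_s(T)\mu_t(T'),\\
\mu_t(ATA')\le\lVert A\rVert\lVert A'\rVert\mu_t(T),\qquad \sup_{t>0}\mu_t(T)=\lVert T\rVert .
\end{gather*}
If $T_k\to T$ in measure, then $\mu_t(T)\le\liminf_k\mu_t(T_k)$. See \cite[Lemmas 2.5 and 3.4]{FK86}.

\item The Fuglede--Kadison determinant $\det A=\exp\int_0^1\log\mu_t(A)\,dt$ is multiplicative on $\M$~\cite{FK52}. For each $A\in\M$ there is a compactly supported probability measure $\nu_A$ on $\mathbb C$, the Brown measure~\cite{Bro86}, such that
\[
\log\det(A+sI)=\int\log|w+s|\,d\nu_A(w),\qquad s\in\mathbb C .
\]

\item Let $\Tr$ be the centre-valued trace. Two projections are equivalent exactly when $\Tr$ agrees on them, and on the subprojections of $p$ it takes every central value between $0$ and $\Tr(p)$ \cite[Section 8.4]{KR86}. A system of $n\times n$ matrix units in $\M$, whose diagonal projections sum to $I$ and begin with $e$, identifies $\U(\M)$ with $M_n(\U(e\M e))$ (cf.~\cite{Nay20}).
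\end{enumerate}

Two convergence tests follow from (i). A sequence $(T_k)$ in $\M$ converges in measure if there are projections $e_j$ with $\tau(e_j)\to1$ such that $(T_ke_j)_k$ is norm Cauchy for each $j$. A series $\sum_k T_k$ in $\U(\M)$ converges in measure if $T_k=T_kf_k$ for projections $f_k$ with $\sum_k\tau(f_k)<\infty$.

\section{A Necessary Growth Condition}\label{sec:growth}

We begin with an obstruction, which shows how large a solution of \eqref{heis} has to be. Suppose that \eqref{heis} holds with $P\in\M$. Induction gives $[P^k,Q]=kP^{k-1}$. Since multiplication is continuous in measure, we may sum the exponential series to obtain
\begin{equation}\label{translate}
\exp(-sP)\,(Q+sI)\exp(sP)=Q,\qquad s\in\mathbb C .
\end{equation}

\begin{prop}\label{prop:lower}
If $P\in\M$ and $Q\in\U(\M)$ satisfy $PQ-QP=I$, then $\gamma(Q)\ge1$.
\end{prop}

\begin{proof}
Multiplying $Q$ by a non-zero scalar does not change $\gamma(Q)$, so we may assume that $\lVert P\rVert\le1$. Fix $0<t<1/2$. Choose a projection $e$ with $\tau(I-e)\le t$ such that $Y=Qe$ has norm at most $\mu_t(Q)$. Note that $\mu_t(Y-Q)=0$. For $|s|=1/t$ put
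\[
Z_s=\exp(-sP)\,(Y+sI)\exp(sP)\in\M .
\]
Then $\lVert Z_s\rVert\le\exp(2/t)\,(\mu_t(Q)+1/t)$. By \eqref{translate} we also have $\mu_t(Z_s-Q)=0$, and hence $\mu_u(Z_s)\le\mu_{u-t}(Q)$ for $u>t$. We use the first estimate for $u<2t$ and the second for $u\ge2t$. This gives
\begin{align*}
\log\det(Y+sI)&=\log\det Z_s\\
&\le 4+2t\log\bigl(\mu_t(Q)+1/t\bigr)+\int_t^{1}\log^+\mu_u(Q)\,du .
\end{align*}
For every $w$, the mean of $\log|w+s|$ over the circle $|s|=1/t$ is at least $\log(1/t)$. Averaging over this circle and using (iii), we get
\begin{equation}\label{lower}
\log\frac1t\le 4+2t\log\bigl(\mu_t(Q)+1/t\bigr)+\int_t^{1}\log^+\mu_u(Q)\,du .
\end{equation}
If $\gamma(Q)<c<1$, then $\log^+\mu_u(Q)\le c/u$ for all small $u$. The right-hand side of \eqref{lower} is then at most $c\log(1/t)+O(1)$ as $t\to0$, which is a contradiction.
\end{proof}

\section{Commutator Representations of Non-Central Operators}\label{sec:noncentral}

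In this section we reduce the description of all commutators in $\U(\M)$ to the single equation \eqref{heis}. The first lemma uses the halving argument familiar from Fack and de la Harpe~\cite{FH80} and from~\cite{KLT20}. We claim no novelty for it, and the number six is unimportant.

\begin{lem}\label{lem:six}
Every $T\in\U(\M)$ is a sum of six commutators.
\end{lem}

\begin{proof}
Let $f_0=I$ and let $f_1,f_2,\dotsc$ be mutually orthogonal projections with $\Tr(f_j)=2^{-j}I$. For $j\ge0$ choose partial isometries $v_{j,1},v_{j,2}$ such that
\[
v_{j,1}^*v_{j,1}+v_{j,2}^*v_{j,2}=f_j,\qquad v_{j,1}v_{j,1}^*=v_{j,2}v_{j,2}^*=f_{j+1}.
\]
Put $T_0=T$ and $T_{j+1}=\sum_i v_{j,i}T_jv_{j,i}^*$. Then $T_j=f_jT_jf_j$, so $T_j\to0$ in measure, and
\[
T_j-T_{j+1}=\sum_{i=1}^2[v_{j,i}^*,\,v_{j,i}T_j].
\]
For $j\ge1$ both entries of these commutators lie in the corner determined by $f_j+f_{j+1}$. Corners with distinct indices of the same parity are orthogonal. If $j$ runs over the positive integers of one parity, we therefore have
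\[
\sum_j[v_{j,i}^*,\,v_{j,i}T_j]=\Bigl[\sum_jv_{j,i}^*,\ \sum_jv_{j,i}T_j\Bigr],\qquad i=1,2,
\]
with convergence in measure. Thus $T_1$ is a sum of four commutators, while $T_0-T_1$ is a sum of two.
\end{proof}

Next we adapt the arguments of Shoda~\cite{Sho36} and Fillmore~\cite{Fil69} to non-commuting entries. Let $\RR$ be a unital complex algebra, and let $E_{k,l}$ be the standard matrix units. Call $D\in M_m(\RR)$ \emph{admissible} if it is similar in $M_m(\RR)$ to a matrix with zero diagonal. Admissible matrices are commutators. Indeed, a matrix $D$ with zero diagonal equals $[\diag(1,\dotsc,m),Y]$, where $Y_{k,l}=D_{k,l}/(k-l)$ for $k\ne l$ and $Y_{k,k}=0$.

\begin{lem}\label{lem:two}
If every element of $\RR$ is a sum of six commutators, then every $A\in M_7(\RR)$ is a sum of two admissible matrices.
\end{lem}

\begin{proof}
We first note that $D$ is admissible if there are an index $l$ and elements $w_k\in\RR$, $k\ne l$, with
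\begin{equation}\label{pivot}
D_{k,k}=D_{k,l}w_k\quad(k\ne l),\qquad D_{l,l}=-\sum_{k\ne l}w_kD_{k,l}.
\end{equation}
In fact, $N=\sum_{k\ne l}w_kE_{l,k}$ has square zero, and $(I+N)D(I-N)$ has zero diagonal.

Write $\sum_{k=1}^7A_{k,k}=\sum_{k=2}^7[a_k,w_k]$. Define $D$ by
\begin{gather*}
D_{k,1}=a_k,\quad D_{k,k}=a_kw_k\quad(k\ge2),\qquad D_{1,1}=-\sum_{k=2}^7w_ka_k,\\
D_{k,2}=A_{k,2}-1\quad(k\ne2),
\end{gather*}
with all other entries zero. Then $D$ satisfies \eqref{pivot} with $l=1$. The diagonal entries of $D'=A-D$ sum to zero, and $D'_{k,2}=1$ for $k\ne2$. Hence $D'$ satisfies \eqref{pivot} with $l=2$ and with $D'_{k,k}$ in place of $w_k$.
\end{proof}

\begin{thm}\label{thm:noncentral}
If $T$ is not in the centre of $\U(\M)$, then there is a non-zero central projection $q\in\M$ such that $Tq$ is a commutator in $\U(\M q)$.
\end{thm}

\begin{proof}
There is a projection $p$ with $(I-p)Tp\ne0$. Otherwise $T$ would commute with all projections, and by (i) with all of $\U(\M)$. By (iv) we can find an integer $n\ge2$, a central projection $q\neq0$ and a projection $e$ below the right support of $(I-p)Tp$ such that $\Tr(e)=q/n$. The range projection $f$ of $(I-p)Te$ is equivalent to $e$ and orthogonal to it. Moreover, $fTe$ has right support $e$ and left support $f$.

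Choose $n\times n$ matrix units in $\M q$ with $E_{1,1}=e$ and $E_{2,2}=f$, where $E_{2,1}$ is the partial isometry in the polar decomposition of $fTe$. Then $Tq$ becomes a matrix over $\U(e\M e)$. Its $(2,1)$ entry is $|fTe|$, which is invertible in $\U(e\M e)$. After conjugation by a diagonal matrix we may assume that this entry is $1$.

For $k=3,\dotsc,n$ in turn we perform two further similarities. Conjugation by $I+yE_{k,2}$ changes only row $k$ and column $2$, and it adds $y$ to the $(k,1)$ entry. We use it to make that entry $1$. Conjugation by $I+wE_{1,k}$ changes only row $1$ and column $k$, and it now subtracts $w$ from the $(k,k)$ entry. We use it to make that entry $0$. Neither step affects the $(2,1)$ entry or the diagonal zeros created earlier.

The diagonal now has the form $(A_1,A_2,0,\dotsc,0)$. Identify $\U(e\M e)$ with $M_7(\RR)$, where $\RR$ is the algebra of operators affiliated with a smaller corner. Lemmas~\ref{lem:six} and~\ref{lem:two} give $A_1+A_2=D+D'$ with $D$ and $D'$ admissible. Conjugation by $I+(D-A_1)E_{1,2}$ changes the diagonal to $(D,D',0,\dotsc,0)$. A final block diagonal similarity shows that $Tq$ is admissible in $M_{7n}(\RR)$, so it is a commutator.
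\end{proof}

\section{The Heisenberg Relation and the Backward Shift}\label{sec:main}

Similarities do not move the identity, so \eqref{heis} requires a different argument. We construct approximate solutions in an increasing sequence of matrix algebras, in such a way that each one agrees up to small rank with four copies of its predecessor. Limits of this kind go back to von Neumann's continuous rings. The idea of tiling approximate representations of an amenable algebra up to small rank appears in the work of Elek~\cite{Ele17} and Bachner~\cite{Bac}. We need an explicit tiling in order to control norms, and we use none of their results.

Rows and columns are numbered from $0$ in this section. Let $B$ and $S$ be the $n\times n$ backward and forward shifts. Suppose that $A$ is an $n\times n$ matrix over a unital algebra, supported on the first subdiagonal, with generating function
\[
f(z)=\sum_{a=0}^{n-2}A_{a+1,a}\,z^a .
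\]
Then $\Delta_B(A)$ is diagonal, with entries $A_{a+1,a}-A_{a,a-1}$, where undefined terms are zero. Its generating function is therefore $(1-z)f(z)$, as in~\cite[Section 5]{GST17}. This vanishes at $z=1$, so $\Delta_B(A)\neq I$. However, for any constant $K$ the choice $A_{a+1,a}=(a+1)I+K$ gives
\begin{equation}\label{divide}
(1-z)f(z)=\sum_{a=0}^{n-1}z^aI+K-(nI+K)z^{n-1}.
\end{equation}
Thus $\Delta_B(A)$ differs from $I$ only in its first and last diagonal entries.

For $K=0$ the entries of $A$ escape to infinity as $n$ grows. We take $K=S$ instead. The advantage is that all the matrices $aI+S$ represent the same operation up to rank one, namely multiplication of a polynomial by $x$, written in powers of $x-a$.

Let $n_j=2^j$ and let $V_j$ be the space of complex polynomials in $x$ of degree less than $n_j$. For $j\ge1$ put $H_j=\mathbb C^{n_j}\otimes V_j$. We call $\delta_a\otimes V_j$ the \emph{fibre} $a$, where $(\delta_a)_{0\le a<n_j}$ is the unit vector basis. Define operators on $H_j$ by
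\begin{align*}
P_j(\delta_a\otimes u)&=\delta_{a-1}\otimes u(x+1),\\
R_j(\delta_a\otimes u)&=\delta_{a+1}\otimes u(x-1),\\
X_j(\delta_a\otimes u)&=\delta_a\otimes\bigl(xu(x)\bmod (x-a)^{n_j}\bigr),
\end{align*}
where $\delta_{-1}=\delta_{n_j}=0$. If the fibre $a$ is given the Taylor basis $((x-a)^b)_b$, then $P_j=B\otimes I$, $R_j=S\otimes I$, and $X_j$ acts on the fibre $a$ as $aI+S$. Hence \eqref{divide} shows that
\begin{equation}\label{approx}
[P_j,X_jR_j]=I\quad\text{on the fibres } 1,\dotsc,n_j-2 .
\end{equation}

The inner product will come from a different basis. For integers $a,b\ge0$, let $a^{(i)}\in\{0,\dotsc,n_i-1\}$ be the residue of $a$ modulo $n_i$, and let $b=\sum_ib_i2^i$ be the binary expansion of $b$. The polynomial
\[
\psi_{a,b}(x)=\prod_{i\ge0}\bigl(x-a^{(i)}\bigr)^{b_in_i}
\]
is monic of degree $b$. We declare the vectors
\[
\xi_{a,b}=\delta_a\otimes\psi_{a,b},\qquad 0\le a,b<n_j,
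\]
to be an orthonormal basis of $H_j$. For $\alpha,\beta\in\{0,1\}$ define $J_{\alpha,\beta}\colon H_j\to H_{j+1}$ by
\[
J_{\alpha,\beta}(\delta_a\otimes u)=\delta_{a+\alpha n_j}\otimes (x-a)^{\beta n_j}u(x).
\]
Then $J_{\alpha,\beta}\,\xi_{a,b}=\xi_{a+\alpha n_j,\,b+\beta n_j}$, so these are four isometries whose ranges form an orthogonal decomposition of $H_{j+1}$. We identify $Y\in\LL(H_j)$ with $\sum_{\alpha,\beta}J_{\alpha,\beta}YJ_{\alpha,\beta}^*\in\LL(H_{j+1})$. The resulting tower is $M_4\subset M_4\otimes M_4\subset\dotsb$. By repeated use of (iv) we regard it as a tower of unital $*$-subalgebras of $\M$. On each of them $\tau$ is the normalised trace.

Let $e_j\in\LL(H_j)$ be the projection onto the span of the $\xi_{a,b}$ with $1\le a\le n_j-2$ and $b\le n_j-2$. Then
\[
e_j\le e_{j+1},\qquad \tau(I-e_j)\le3/n_j .
\]
Finally, let $S_j\xi_{a,b}=\xi_{a,b+1}$ for $b\le n_j-2$ and $S_j\xi_{a,n_j-1}=0$, and put $N_j=X_j-S_j$.

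\begin{lem}\label{lem:tile}
For $\alpha,\beta\in\{0,1\}$ the identity
\[
Y_{j+1}J_{\alpha,\beta}(\delta_a\otimes u)=J_{\alpha,\beta}Y_j(\delta_a\otimes u)
\]
holds for $Y=P$ if $a\ge1$, for $Y=R$ if $a\le n_j-2$, and for $Y=X,S,N$ if $\deg u\le n_j-2$. In all five cases $Y_ke_j=Y_je_j$ for $k\ge j$.
\end{lem}

\begin{proof}
The substitution $x\mapsto x\pm1$ turns $(x-a)^{\beta n_j}$ into $(x-(a\mp1))^{\beta n_j}$. This proves the claims for $P$ and $R$. If $\deg u\le n_j-2$, then $xu\in V_j$ and $x(x-a)^{\beta n_j}u\in V_{j+1}$. No reduction then takes place in $X_j$ or $X_{j+1}$, which proves the claim for $X$. The claim for $S$ is clear on the basis vectors, and the one for $N$ follows. Thus $Y_{j+1}e_j=Y_je_j$, and we iterate using $e_j\le e_{j+1}$.
\end{proof}

\begin{rmk}
This already solves \eqref{heis}. By Lemma~\ref{lem:tile} the sequences $(P_j)$, $(R_j)$ and $(X_j)$ converge in measure, and by \eqref{approx} their limits satisfy $[P,XR]=I$. The remaining work serves to make $P$ bounded and to reach the bound of Proposition~\ref{prop:lower}.
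\end{rmk}

By a \emph{block} of an operator on $H_j$ we mean the matrix, in the bases $(\xi_{a,b})_b$, of its component from one fibre to another. We estimate the blocks one diagonal at a time.

\begin{lem}\label{lem:entries}
Let $n=n_j$. Every block $A$ of $P_j$, $R_j$ or $N_j$ is upper triangular and satisfies
\begin{equation}\label{entries}
|A_{b-r,b}|\le 5n^2\,\frac{(4n^2)^r}{r!},\qquad 0\le r\le b .
\end{equation}
\end{lem}

\begin{proof}
Say that an upper triangular matrix $A$ has \emph{type} $L$ if its diagonal entries are $1$ and $|A_{b-r,b}|\le L^r/r!$ for all $b,r$. Direct sums preserve the type, and by the binomial theorem types add under multiplication. Let $T_{j,c}$ be the matrix of $u(x)\mapsto u(x+c)$ in the monomial basis of $V_j$. Its entries are $\binom br c^r$, so $T_{j,c}$ and its inverse $T_{j,-c}$ have type $n_j|c|$.

For $a\ge0$ let $G_{j,a}$ be the matrix whose columns are the coefficients of $\psi_{a,b}$, $0\le b<n_j$. With $c=a^{(j)}$ we have $\psi_{a,b+n_j}(x+c)=x^{n_j}\psi_{a,b}(x+c)$ for $b<n_j$. This means that
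\[
T_{j+1,c}\,G_{j+1,a}=(T_{j,c}\,G_{j,a})\oplus(T_{j,c}\,G_{j,a}).
\]
Since $G_{0,a}=1$ and $2n_j^2+n_j^2+n_j^2=n_{j+1}^2$, induction shows that $G_{j,a}$ and $G_{j,a}^{-1}$ have type $n_j^2$.

The non-zero blocks of $P_j$ are $G_{j,a-1}^{-1}T_{j,1}G_{j,a}$, and those of $R_j$ are their inverses. All of them have type $3n^2$. The block of $X_j$ on the fibre $a$ is $aI+F^{-1}SF$, where $F=T_{j,a}G_{j,a}$ and $F^{-1}$ have type $2n^2$. The matrix $F^{-1}SF$ agrees with $S$ below the main diagonal. For $r\ge0$ its $(b-r,b)$ entry has modulus at most
\[
\sum_{l+m=r+1}\frac{(2n^2)^l}{l!}\,\frac{(2n^2)^m}{m!}=\frac{(4n^2)^{r+1}}{(r+1)!}.
\]
As $a<n$, this gives \eqref{entries} for $N_j$.
\end{proof}

We will suppress these entries by a diagonal similarity, built from the van der Corput sequence $\sigma(b)=\sum_ib_i2^{-i-1}$. Note that $\sigma$ maps $\{0,\dotsc,n_j-1\}$ onto $\{l/n_j: 0\le l<n_j\}$, and that
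\begin{equation}\label{vdc}
\sigma(b+\beta n_j)=\sigma(b)+\sigma(\beta)/n_j,\qquad 0\le b<n_j,\ \beta\ge0 .
\end{equation}
Define a decreasing function $h$ on $(0,1]$ and weights $W(b)$, $b\ge0$, by
\[
h(t)=\frac1t+\frac1{t(1-\log t)},\qquad W(b)=\exp\sum_{c=1}^bh(\sigma(c)).
\]

\begin{lem}\label{lem:weights}
There is an absolute constant $C_0$ such that the increasing function
\[
\Lambda(y)=\frac{C_0\,y}{\sqrt{1+\log y}},\qquad y\ge1,
\]
has the following property. If $n\ge2$ and $A$ is an upper triangular matrix of any finite size which satisfies \eqref{entries}, then the matrix with entries $A_{b',b}\,W(b')/W(b)$ has norm at most $\exp\Lambda(n)$.
\end{lem}

\begin{proof}
Put $\phi(r)=r(1+\log r)$. Let $m$ be a power of $2$, and let $c$ run over $m$ consecutive positive integers. By \eqref{vdc} each interval $[(l-1)/m,\,l/m)$, $1\le l\le m$, contains exactly one of the points $\sigma(c)$. Hence
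\[
\sum_ch(\sigma(c))\ge\sum_{l=1}^mh(l/m)\ge m\int_{1/m}^1h(t)\,dt=m\log\phi(m).
\]
A run of $r\ge1$ consecutive positive integers splits into runs whose lengths $m_i$ are distinct powers of $2$. We have $\phi(r)\le(r/m_i)^2\phi(m_i)$ and
\[
\sum_im_i\log(r/m_i)\le\sum_i\sqrt{rm_i}\le4r .
\]
The sum of $h(\sigma(c))$ over the whole run is therefore at least $r\log\phi(r)-8r$. With $C=\exp 8$ this gives $W(b-r)/W(b)\le(C/\phi(r))^r$.

Summing over the diagonals, we find that the norm in question is at most
\[
5n^2\Bigl(1+\sum_{r\ge1}\frac1{r!}\Bigl(\frac{4Cn^2}{r(1+\log r)}\Bigr)^r\Bigr).
\]
The terms with $r\le\sqrt n$ contribute at most $2(4Cn^2)^{\sqrt n}$ to the sum. For $r>\sqrt n$ we use $1+\log r\ge(1+\log n)/2$ and $r^r\ge r!$. These terms contribute at most
\[
\sum_{r\ge0}\Bigl(\frac{y^r}{r!}\Bigr)^2\le\exp(2y),\qquad\text{where } y=n\sqrt{\frac{8C}{1+\log n}} .
\]
The claim follows for $C_0$ large enough.
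\end{proof}

\begin{thm}\label{thm:main}
Let $\M$ be a von Neumann algebra of type $\mathrm{II}_1$ with a faithful normal tracial state. There exist $P\in\M$ with $\lVert P\rVert\le1$ and $Q\in\U(\M)$ such that
\[
PQ-QP=I\qquad\text{and}\qquad\limsup_{t\to0}\,t\log\mu_t(Q)=1 .
\]
No solution with $P$ bounded has a smaller upper limit.
\end{thm}

\begin{proof}
In view of Proposition~\ref{prop:lower} it is enough to find a solution with $\lVert P\rVert\le1$ and $\gamma(Q)\le1$. Put
\[
W_0(a)=\exp\sum_{c=1}^a\Lambda\bigl(2/\sigma(c)\bigr),
\]
and define $D_k\in\LL(H_k)$ by $D_k\xi_{a,b}=W_0(a)W(b)\xi_{a,b}$. For $Y=P,R,X,S,N$ write $\widetilde Y_k=D_kY_kD_k^{-1}$. Observe that $D_k$ commutes with $e_j$ for $j\le k$.

\smallskip
\emph{Convergence.}
Fix $j$ and let $n=n_j$. By Lemma~\ref{lem:tile} we have $\widetilde Y_ke_j=D_k(Y_je_j)D_k^{-1}$ for $k\ge j$. To see that this sequence is norm Cauchy, it suffices to consider $D_kED_k^{-1}$, where $E$ is the matrix unit of $\LL(H_j)$ taking $\xi_{a,b}$ to $\xi_{a',b'}$. This operator acts by
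\[
\xi_{a+\alpha n,\,b+\beta n}\mapsto
\frac{W_0(a'+\alpha n)\,W(b'+\beta n)}{W_0(a+\alpha n)\,W(b+\beta n)}\;\xi_{a'+\alpha n,\,b'+\beta n}
\]
for $0\le\alpha,\beta<2^{k-j}$, and it vanishes on the other basis vectors. After cancellation the fraction involves only the numbers $\sigma(c+\alpha n)$ and $\sigma(c+\beta n)$ with $1\le c<n$, and for these $c$ we have $\sigma(c)\ge1/n$. By \eqref{vdc} the fraction thus equals $\Phi(\sigma(\alpha),\sigma(\beta))$ for a continuous function $\Phi$ on $[0,1]^2$ which does not depend on $k$.

When $D_kED_k^{-1}$ is regarded as an element of $\LL(H_l)$, $l>k$, the indices $\alpha$ and $\beta$ inside $\Phi$ are reduced modulo $2^{k-j}$. This changes $\sigma(\alpha)$ and $\sigma(\beta)$ by at most $2^{j-k}$. The Cauchy property now follows from the uniform continuity of $\Phi$.

Consequently $\widetilde P_k$, $\widetilde R_k$ and $\widetilde X_k$ converge in measure. Let
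\[
P=\lim_k\widetilde P_k,\qquad Q=\lim_k\widetilde X_k\widetilde R_k .
\]
By \eqref{approx} we have $[\widetilde P_k,\widetilde X_k\widetilde R_k]\,e_k=e_k$. Since $\tau(e_k)\to1$, it follows that $[P,Q]=I$.

\smallskip
\emph{The norm of $P$.}
Let $1\le a<n_k$, and let $i\le k$ be the least index for which $n_i$ does not divide $a$. Then $1/n_i\le\sigma(a)<2/n_i$, so
\[
\exp\Lambda(n_i)\le\frac{W_0(a)}{W_0(a-1)}\le\exp\Lambda(2n_i).
\]
By repeated use of Lemma~\ref{lem:tile}, the block of $P_k$ from the fibre $a$ to the fibre $a-1$ is a direct sum of copies of a block of $P_i$. It therefore satisfies \eqref{entries} with $n=n_i$. By Lemma~\ref{lem:weights} the corresponding block of $\widetilde P_k$ has norm at most
\[
\frac{W_0(a-1)}{W_0(a)}\exp\Lambda(n_i)\le1 .
\]
Since $\widetilde P_k$ is a block shift, $\lVert\widetilde P_k\rVert\le1$. By (ii) we conclude that $P\in\M$ and $\lVert P\rVert\le1$.

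\smallskip
\emph{The growth of $Q$.}
In the same way, the block of $\widetilde R_k$ from the fibre $a-1$ to the fibre $a$ has norm at most $\exp(2\Lambda(2n_i))$. The range of $e_j$ lies in the sum of those fibres $a-1$ for which $n_j$ does not divide $a$, and for these $i\le j$. Moreover $N_ke_j=N_je_j$, so Lemmas~\ref{lem:entries} and~\ref{lem:weights} also apply to $\widetilde N_ke_j$. For $k\ge j$ we obtain
\[
\lVert\widetilde R_ke_j\rVert\le\exp\bigl(2\Lambda(2n_j)\bigr),\qquad
\lVert\widetilde N_ke_j\rVert\le\exp\Lambda(n_j).
\]
On each fibre $\widetilde S_k$ is a weighted shift whose weights are the numbers $\exp h(l/n_k)$, $1\le l<n_k$, in some order. Fewer than $tn_k$ of them exceed $\exp h(t)$, so $\mu_t(\widetilde S_k)\le\exp h(t)$ for $0<t<1$. Since $\widetilde X_k=\widetilde S_k+\widetilde N_k$ and $\tau(I-e_j)\le3/n_j$, it follows from (ii) that
\[
\mu_{t+6/n_j}(Q)\le\bigl(\exp h(t)+\exp\Lambda(n_j)\bigr)\exp\bigl(2\Lambda(2n_j)\bigr).
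\]

Fix $\varepsilon>0$. For small $t$ choose $j$ with $6/n_j\le\varepsilon t<12/n_j$. As $t\to0$ we have $\Lambda(2n_j)=o(1/t)$ and $th(t)\to1$, whence
\[
\log\mu_{(1+\varepsilon)t}(Q)\le\frac{1+o(1)}{t}.
\]
Thus $\gamma(Q)\le1+\varepsilon$. Since $Q$ does not depend on $\varepsilon$, the proof is complete.
\end{proof}

Together with Section~\ref{sec:noncentral} this describes all commutators in the type $\mathrm{II}_1$ case.

\begin{cor}\label{cor:all}
For a non-zero finite von Neumann algebra $\M$ the following are equivalent.
\begin{enumerate}[(a)]
\item $\M$ is of type $\mathrm{II}_1$.
\item Every element of $\U(\M)$ is a single commutator in $\U(\M)$.
\item The identity is a commutator in $\U(\M)$.
\end{enumerate}
\end{cor}

\begin{proof}
Assume (a). The algebra $\M$ is a direct sum of algebras $\M_i$ with faithful normal tracial states, and $\U(\M)=\prod_i\U(\M_i)$. We may therefore suppose that $\M$ has such a state.

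Let $T\in\U(\M)$. Choose a maximal orthogonal family $(q_i)$ of non-zero central projections such that $Tq_i=[A_i,Y_i]$ for some $A_i,Y_i\in\U(\M q_i)$. Suppose that $q=I-\sum_iq_i$ is non-zero. If $Tq$ is not central, then Theorem~\ref{thm:noncentral} contradicts maximality. If $Tq$ is central, then $Tq=[Pq,TQq]$ with $P$ and $Q$ from Theorem~\ref{thm:main}, which again contradicts maximality. Hence $q=0$ and $T=[\sum_iA_i,\sum_iY_i]$. This proves (b), which clearly implies (c).

If (a) fails, then $\U(\M)$ has a direct summand consisting of the $n\times n$ matrices over a commutative algebra. Commutators have trace zero there, so (c) fails.
\end{proof}

\begin{rmk}
Haagerup and Schultz~\cite{HS07} extended the Brown measure to all $T\in\U(\M)$ with $\tau(\log(1+|T|))<\infty$. The operator $Q$ of Theorem~\ref{thm:main} satisfies $\tau\bigl((\log(1+|Q|))^p\bigr)<\infty$ for every $0<p<1$. By \eqref{translate} it is similar to each of its translates $Q+sI$, through invertible elements of $\M$. No probability measure on $\mathbb C$ is translation invariant. Hence the Brown measure cannot be extended to any of these larger classes while remaining invariant under similarity and covariant under translation.
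\end{rmk}

Two questions are left open by these arguments. The proof of Proposition~\ref{prop:lower} uses the boundedness of $P$. Does \eqref{heis} have a solution with both operators unbounded and $\gamma(P)=\gamma(Q)=0$? Secondly, the similarities in Section~\ref{sec:noncentral} are unbounded in general. Does every $T\in\U(\M)$ lie in the range of $\Delta_P$ for some bounded $P$?

\end{document}
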